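# On the spectral statistics of chaotic quantum maps with a small random impurity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bohigas–Giannoni–Schmit prediction for quantum maps whose only randomness is a scatterer acting on a small subspace. A deterministic $N\times N$ unitary matrix is composed with a Haar unitary on a fixed subspace of dimension $K$. If $K\to\infty$ and the subspace obeys a mean ergodic theorem on the time scale $N/K$, then the unfolded spectrum has Wigner–Dyson statistics for most realisations of the scatterer. This covers quantized ergodic maps with an impurity of arbitrarily small volume. For cat maps in prime dimension it gives the smallest possible $K$, up to an arbitrarily slowly diverging factor. The proof reads the local spectrum off the exchangeable diagonal of a Hua–Pickrell matrix.

## 1 Introduction

### 1.1 History of the problem

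Let $U$ be an $N\times N$ unitary matrix quantizing a volume-preserving map. Bohigas, Giannoni and Schmit [BGS] conjectured that chaotic classical dynamics leads to random matrix eigenvalue statistics. There are persuasive semiclassical derivations [Be, MHBHA], but to our knowledge there is no proof for any chaotic map. Some genericity is also necessary, since quantum cat maps can have very degenerate spectra [HB, Ke]. Zirnbauer [Zi] therefore proposed to read the conjecture as a statement about a deterministic map composed with noise, and gave a non-rigorous argument for it.

Rigorous universality theorems are available when the noise is spread over the whole Hilbert space. Johansson [Jo] and Landon, Sosoe and Yau [LSY] treat Gaussian perturbations, and Che and Landon [CL] treat sums of randomly rotated matrices. Such theorems do not distinguish chaotic from integrable systems. The work on band matrices in [BEYY] and the loop equation method of Bourgade and Huang, as applied in [GHW], also concern models with randomness throughout the matrix. At the other extreme, a single point scatterer produces statistics which are not those of a random matrix [Se, BGeS].

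We address the situation in which the noise is confined to a small part of phase space. The deterministic dynamics must then carry the randomness to the rest of the system. We know of no earlier proof of Wigner–Dyson statistics for a chaotic map in this situation. We give one, in both the unitary and the orthogonal symmetry class.

The scatterer is always taken from a circular ensemble, and the proof depends on this. The conjecture for an individual deterministic map remains open, as does Zirnbauer's version with only a few random parameters.

### 1.2 The main result

All objects depend on $N$, and $\|\cdot\|_2$ is the unnormalised Hilbert–Schmidt norm.

**Definition 1.1.** Let $U$ be a deterministic $N\times N$ unitary matrix. Let $J:\mathbb C^K\to\mathbb C^N$ be a deterministic isometry, and put $P=JJ^*$. We consider two cases.

- For $\beta=2$, the matrix $V$ is Haar distributed on $\mathbb U(K)$ (the CUE).
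- For $\beta=1$, the matrix $U$ is symmetric, $J$ is real, and $V=XX^{\mathsf T}$ with $X$ Haar distributed on $\mathbb U(K)$ (the COE).

The *perturbed map* and the *open map* are
$$W=U\,(1-P+JVJ^*),\qquad T=U(1-P).$$

We unfold the spectrum by its mean counting function. Let $\mu$ be the expected empirical distribution of the eigenangles of $W$. Let $F$ be a right-continuous distribution function of the $2\pi$-periodic extension of $N\mu$ to $\mathbb R$. Counting with multiplicity, set
$$\Xi_N=\{F(\theta):\ \theta\in\mathbb R,\ e^{i\theta}\text{ is an eigenvalue of }W\}.$$
This configuration has period $N$ and has $N$ points in each period. We denote its consecutive spacings in one period by $\mathsf s_1,\dots,\mathsf s_N$.

Configurations carry the vague topology. We write $\mathrm{Sine}_\beta$ for the limit in law of $\{N\theta_j/2\pi\}$, where $\theta_j\in(-\pi,\pi]$ are the eigenangles of the CUE or COE. Both processes are stationary. They are ergodic because their correlation kernels decay; see [Me, AGZ], and [DM] for general $\beta$. The probability $E_\beta(s)$ that an interval of length $s$ contains no point is smooth in $s$, and $-E_\beta'$ is the tail of the Gaudin–Mehta spacing law.

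**Definition 1.2.** The *quantum variance* of the impurity at time $n$ is
$$v(n)=\frac1N\Big\|\frac{N}{nK}\sum_{m=0}^{n-1}U^{-m}PU^m-1\Big\|_2^2 .$$
For $L\ge1$ we write $n_L=\lceil LN/K\rceil$.

**Theorem 1.3.** *Let $\beta\in\{1,2\}$. Suppose that $K\to\infty$ and*
$$\inf_{L\ge1}\ \limsup_{N\to\infty}\ v(n_L)=0. \tag{E}$$

1. *If $x$ is uniform on $[0,N]$ and independent of $V$, then $\Xi_N-x$ converges in law to $\mathrm{Sine}_\beta$.*
2. *For every bounded continuous function $f$ of a configuration,*
$$\frac1N\int_0^Nf(\Xi_N-x)\,dx\longrightarrow\mathbb E f(\mathrm{Sine}_\beta)\quad\text{in probability.}$$
3. *For every $s>0$,*
$$\frac1N\#\{j:\mathsf s_j>s\}\longrightarrow-E_\beta'(s)\quad\text{in probability.}$$

Hypothesis (E) involves only $U$ and $P$, and no separate assumption is made on the spectrum of $U$. The theorem is deduced from a criterion at a single angle, with no averaging over the spectrum.

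**Theorem 1.4.** *Suppose that $1-T$ is invertible, and put $Z=(1+T)(1-T)^{-1}$ and $D=\operatorname{Re}\operatorname{Tr}Z$. Suppose that*
$$D\to\infty,\qquad \|Z\|_2/D\to0.$$
*Then $\{D\theta_j/2\pi\}$ converges in law to $\mathrm{Sine}_\beta$, where $\theta_j\in(-\pi,\pi]$ are the eigenangles of $W$.*

**Remark 1.5.** Both hypotheses of Theorem 1.3 have a role. If $K$ is bounded, interlacing keeps the number of eigenvalues of $W$ in any arc within $2K$ of its mean, whereas $\mathrm{Sine}_\beta$ has unbounded number variance. If $U$ commutes with $P$, as for an integrable map and an invariant region, then $N-K$ eigenvalues do not move at all.

### 1.3 Consequences for quantum maps

The following corollaries are proved in Section 3.

**Corollary 1.6 (ergodic maps).** *Let $\kappa$ be an ergodic measure-preserving map of a probability space, and let $\mathcal O$ be a set of positive volume. Suppose that for each fixed $m\ge0$,*
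$$\frac1N\operatorname{Tr}\big(PU^{-m}PU^m\big)\longrightarrow\operatorname{vol}\big(\mathcal O\cap\kappa^{-m}\mathcal O\big). \tag{1}$$
*Then the conclusions of Theorem 1.3 hold.*

Condition (1) is what Egorov's theorem gives when $U$ quantizes $\kappa$ and $P$ quantizes $\mathcal O$. It holds, for example, for quantized Anosov maps of the torus [BDB] and for the baker's map [DNW], with $P$ the projection onto the position states in an interval. The interval may be arbitrarily short.

For cat maps the impurity can be far smaller. Let $\mathcal A\in SL_2(\mathbb Z)$ be hyperbolic and let $N$ be an odd prime. The quantum cat map [HB] is the image $U$ of $\mathcal A$ under the projective Weil representation of $SL_2(\mathbb Z/N)$ on $\mathbb C^N$. It is symmetric when $\mathcal A_{11}=\mathcal A_{22}$. Let $\mathsf p$ be the least $m\geq 1$ with $\mathcal A^m\equiv\pm1 \pmod N$.

**Corollary 1.7 (cat maps).** *Let $P$ be the projection onto any $K$ position states, and let $N\to\infty$ through primes.*

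- *If $K\mathsf p/N\to\infty$, then the conclusions of Theorem 1.3 hold.*
- *If $\limsup (K+1)\mathsf p/N<\frac12$, then conclusion 3 fails.*

*In particular, $K\ge N^{1/2+\varepsilon}$ suffices along a set of primes of density one.*

Finally, for a subspace in generic position, any diverging rank is enough.

**Corollary 1.8 (generic subspaces).** *Let $\beta=2$ and $K\to\infty$. Let $P$ be a uniformly random projection of rank $K$, independent of $V$. Suppose that*
$$\sup_{L\ge1}\ \limsup_{N\to\infty}\ \frac1{N^2}\sum_{m=1}^{n_L}|\operatorname{Tr}U^m|^2<\infty.$$
*Then conclusion 3 holds, with the unfolding computed conditionally on $P$.*

This applies, for instance, when the eigenvalues of $U$ are equally spaced.

### 1.4 The strategy of proof

The main input is an idea of Assiotis, Keating and Warren [AKW]. They study a CUE matrix near one point of the circle through its Cayley transform, which has a Hua–Pickrell law. They then replace the eigenvalues of this matrix by its diagonal entries. The entries are exchangeable, and by consistency the joint law of any $k$ of them does not depend on $N$.

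In [AKW] and its sequel [AGKW], this controls moments in an exactly solvable ensemble. We use it to identify the local limit of an ensemble for which we have no formula for the eigenvalue density. There are three steps.

First, the Cayley transform of $W$ equals $A+B^*CB$, where $A$ and $B$ are deterministic and $C$ is a Hua–Pickrell matrix. This is a form of Krein's resolvent formula, and of the Poisson kernel of Hua [Hua] used in scattering theory [MPS, Br].

Second, we test this matrix against $k$ independent Gaussian vectors. Consistency reduces $C$ to size $k$, while $A$ and $B$ enter only through two traces. The resulting diagonal entries are conditionally i.i.d., and their conditional characteristic function determines the local spectrum. The recovery of a point process from the corners of a matrix is due to Olshanski and Vershik [OV] and Borodin and Olshanski [BO]. Versions for entire functions appear in [CNN, As], and the Cauchy law for $k=1$ is studied in [AW].

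Third, we show that (E) makes most states escape from the open map in time of order $N/K$. This gives the hypotheses of Theorem 1.4 at most angles. Here we adapt Haraux's passage from observability to stabilisation [Ha] and the harmonic function proof of Kolmogorov's weak-type inequality. Quantum ergodicity was used as a route to universality, by a different mechanism, in [BEYY].

## 2 Preliminaries and proof of the main result

### 2.1 Preliminaries on the Hua–Pickrell measures

Let $\mathbb F=\mathbb C$ if $\beta=2$ and $\mathbb F=\mathbb R$ if $\beta=1$. Let $\mathfrak M_k$ be the law of $-i(1+V)(1-V)^{-1}$, with $V$ in the CUE or COE of size $k$. This is the Hua–Pickrell measure with parameter zero on self-adjoint matrices over $\mathbb F$. Its density is proportional to $\det(1+C^2)^{-1-\beta(k-1)/2}$.

Invariance under conjugation and consistency under taking corners combine into the following statement.

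**Proposition 2.1** ([Hua, Br, Ne]; for $\beta=2$ see also [BO, Proposition 3.1]). *Let $C$ have law $\mathfrak M_K$. Let $Q$ be a deterministic $K\times k$ matrix over $\mathbb F$ with $Q^*Q=1$. Then $Q^*CQ$ has law $\mathfrak M_k$.*

### 2.2 The perturbed map via the Hua–Pickrell measures

Suppose that $R=(1-T)^{-1}$ exists. Since $Z=2R-1$ and $T^*T=1-P$,
$$\tfrac12(Z+Z^*)=R^*(1-T^*T)R=R^*PR,\qquad D=\|PR\|_2^2. \tag{2}$$

**Proposition 2.2.** *Almost surely $1-W$ is invertible. The matrix $H=-i(1+W)(1-W)^{-1}$, whose eigenvalues are $\cot(\theta_j/2)$, is conjugate by a deterministic unitary to*
$$A+B^*CB .$$
*Here $C$ has law $\mathfrak M_K$, while $A=A^*$ and $B$ are deterministic matrices over $\mathbb F$ with*
$$\operatorname{Tr}B^*B=D,\qquad\|A\|_2^2+\|B^*B\|_2^2=\|Z\|_2^2 .$$

*Proof.* Put $B=J^*R$, $Y=RUJ$ and $S=J^*Y$. The equation $(1-T)Y=UJ$ reads
$$U^*Y=(1-P)Y+J.$$
The two terms on the right have orthogonal ranges, so $Y^*Y=Y^*(1-P)Y+1$. Hence $S^*S=Y^*PY=1$, and $S$ is unitary. The same equation gives $T^*Y=(1-P)Y$. Therefore $(1-T^*)Y=JS$, that is, $Y=B^*S$.

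Since $W=T+UJVJ^*$, the Woodbury identity gives
$$(1-W)^{-1}=R+B^*SV(1-SV)^{-1}B$$
whenever $1-SV$ is invertible. By (2) we have $Z=B^*B+iA$ with $A$ self-adjoint, and this gives the two stated identities. It follows that
$$H=A+B^*CB,\qquad C=-i(1+SV)(1-SV)^{-1}.$$
If $\beta=2$, then $SV$ is Haar distributed and the proof is complete.

If $\beta=1$, then $R^{\mathsf T}=U^{-1}RU$. Hence $S$ is symmetric and $B^{\mathsf T}=U^{-1}B^*S$. Choose symmetric unitary square roots of $U$ and $S$, and set
$$A'=U^{-1/2}AU^{1/2},\qquad B'=S^{-1/2}BU^{1/2},\qquad C'=S^{-1/2}CS^{1/2}.$$
Then $U^{-1/2}HU^{1/2}=A'+B'^*C'B'$. We have $B'^{\mathsf T}=B'^*$, so $B'$ is real. The matrix $U^{-1/2}ZU^{1/2}$ is symmetric, so $A'$ is real. Finally, $C'$ is the Cayley transform of $S^{1/2}VS^{1/2}$, which has the COE law. ∎

From now on we identify $H$ with $A+B^*CB$ and put $\sigma=\operatorname{Tr}A/D$. Let $g_1,g_2,\dots$ be independent standard Gaussian vectors in $\mathbb F^N$, independent of $C$, whose coordinates have mean square one. Define the exchangeable sequence
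$$\mathsf d_j=\frac{g_j^*Hg_j}{D}-\sigma .$$

**Proposition 2.3.** *Under the hypotheses of Theorem 1.4, for every $k$ the vector $(\mathsf d_1,\dots,\mathsf d_k)$ converges in law to the diagonal of a matrix with law $\mathfrak M_k$.*

*Proof.* We have $D=\operatorname{Tr}B^*B\le\sqrt K\,\|Z\|_2$, so $K\to\infty$. We may therefore assume that $K\ge k$.

Let $G$ be the matrix with columns $g_1,\dots,g_k$, and put $\Sigma=G^*B^*BG/D$. By polar decomposition, $BG=\sqrt D\,Q\Sigma^{1/2}$ with $Q^*Q=1$. Hence
$$\frac{G^*HG}{D}-\sigma=\Big(\frac{G^*AG}{D}-\sigma\Big)+\Sigma^{1/2}(Q^*CQ)\Sigma^{1/2}.$$
By Proposition 2.1, the conditional law of $Q^*CQ$ given $G$ is $\mathfrak M_k$.

For a deterministic self-adjoint $X$ over $\mathbb F$, each entry of $G^*XG-(\operatorname{Tr}X)1$ has mean zero and variance at most $2\|X\|_2^2$. Both $\|A\|_2$ and $\|B^*B\|_2$ are $o(D)$. So the first bracket tends to $0$ and $\Sigma$ tends to the identity, in probability. ∎

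*Proof of Theorem 1.4.* Let $y_l=\cot(\theta_l/2)/D$ be the eigenvalues of $H/D$, and define
$$\xi_N(w)=e^{\sigma w}\prod_{l=1}^N(1-wy_l).$$
Given $H$, the variables $\mathsf d_j$ are i.i.d. with characteristic function
$$\Phi(t)=e^{-it\sigma}\prod_{l=1}^N\Big(1-\frac{2ity_l}{\beta}\Big)^{-\beta/2}.$$
Note that $2/\beta$ is an integer and that
$$\Phi(t)^{2/\beta}=1/\xi_N(2it/\beta). \tag{3}$$

*Tightness.* Put $q=\sum_l y_l^2$ and $\gamma=\sum_l y_l-\sigma$. We have $|\Phi(t)|^2\le(1+t^2q)^{-1/2}$, and so
$$(1-2^{-1/2})\,\mathbb P(q>t^{-2})\le1-\mathbb E|\Phi(t)|^2=1-\mathbb E e^{it(\mathsf d_1-\mathsf d_2)}.$$
By Proposition 2.3 the right side tends to zero as $t\to0$, uniformly in $N$. Thus $q$ is tight.

Given $H$, the variable $\mathsf d_1$ has mean $\gamma$ and variance $2q/\beta$. Since $\mathsf d_1$ and $q$ are tight, so is $\gamma$. The inequality $|(1-a)e^a|\le e^{|a|^2/2}$, valid for $a\in\mathbb C$, gives
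$$|\xi_N(w)|\le\exp\big(|\gamma||w|+q|w|^2/2\big).$$
By Montel's theorem, $(\xi_N)$ is tight in the space of entire functions with the topology of locally uniform convergence.

*Identification of the limit.* Let $t_1,\dots,t_k$ be real. By (3) and conditional independence,
$$\mathbb E\prod_{j=1}^k\frac1{\xi_N(it_j)}$$
is a value of the joint characteristic function of $\mathsf d_1,\dots,\mathsf d_{2k/\beta}$. By Proposition 2.3 it converges to a limit depending only on $\beta$ and the $t_j$.

The variables $1/\xi_N(it)$ lie in the closed unit disc, and complex conjugation replaces $t$ by $-t$. These moments therefore determine the finite-dimensional distributions on the imaginary axis of any subsequential limit. They consequently determine its law as an entire function. So $\xi_N$ converges in law to a function $\xi$, with $\xi(0)=1$, whose law depends only on $\beta$.

By Hurwitz's theorem, the zeros $D\tan(\theta_l/2)$ of $\xi_N$ converge in law to the zeros of $\xi$. Since $D\to\infty$, the points $D\theta_l/2\pi$ converge in law to those zeros divided by $\pi$.

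It remains to name this limit. Take $K=N$ and $U=J=1$. Then $T=0$, $Z=1$ and $D=N$, so the hypotheses hold, and $W$ is a CUE or COE matrix. The limit is therefore $\mathrm{Sine}_\beta$. ∎

### 2.3 Preliminaries on the open map

Define the fraction of states surviving until time $n$ by
$$\eta(n)=\frac1N\|T^n\|_2^2 .$$
From $T^*T=1-P$ we get the telescoping identity
$$\sum_{m=0}^{n-1}T^{*m}PT^m=1-T^{*n}T^n. \tag{4}$$
In particular, $\eta$ is non-increasing.

**Lemma 2.4.** *Suppose that $\ell=nK/N\ge1$ and $v(n)\le\varepsilon$, where $0<\varepsilon\le1$. Then for all $j\ge0$,*
$$\eta(jn)\le6\varepsilon+\Big(1-\frac{\varepsilon}{2\ell}\Big)^j .$$
*Consequently, (E) implies*
$$\lim_{L\to\infty}\ \limsup_{N\to\infty}\ \eta(n_L)=0. \tag{5}$$

*Proof.* Define $O_U,O_T:\mathbb C^N\to(\mathbb C^K)^n$ by
$$O_U\psi=(J^*U^m\psi)_{0\le m<n},\qquad O_T\psi=(J^*T^m\psi)_{0\le m<n}.$$
Put
$$M=O_U^*O_U=\sum_{m<n}U^{-m}PU^m,\qquad M'=O_T^*O_T=1-T^{*n}T^n.$$

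Duhamel's formula $U^m=T^m+\sum_{i<m}U^{m-i}PT^i$ shows that $O_U=\Lambda O_T$. Here $\Lambda$ is block lower triangular, with blocks $J^*U^{m-i}J$ for $i\le m$. It is the lower triangular part of $O_UO_U^*$, so
$$\|\Lambda\|_2^2\le\|M\|_2^2=N\ell^2(1+v(n))\le2N\ell^2 .$$
Thus $\Lambda$ has at most $2\varepsilon N$ singular values above $\ell/\sqrt\varepsilon$. By the definition of $v(n)$, the matrix $M$ has at most $4\varepsilon N$ eigenvalues below $\ell/2$.

Hence, on a subspace of $\mathbb C^N$ of codimension at most $6\varepsilon N$,
$$\frac\ell2\|\psi\|^2\le\|O_U\psi\|^2=\|\Lambda O_T\psi\|^2\le\frac{\ell^2}{\varepsilon}\|O_T\psi\|^2 .$$
By the min–max principle, $M'$ has at most $6\varepsilon N$ eigenvalues below $c=\varepsilon/2\ell$. Since $0\le T^{jn}T^{*jn}\le1$, we obtain
$$\eta(jn)-\eta((j+1)n)=\frac1N\operatorname{Tr}\big(T^{jn}T^{*jn}M'\big)\ge c\,\big(\eta(jn)-6\varepsilon\big).$$
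Iterating gives the first claim.

For the second, fix $\varepsilon$ and use (E) to choose $L$ with $v(n_L)\le\varepsilon$ for all large $N$. Then $\ell\le L+1$ and $jn_L\le n_{j(L+1)}$. Let $N\to\infty$, then $j\to\infty$, and then $\varepsilon\to0$. ∎

For $|w|<1$, put $Z(w)=(1+wT)(1-wT)^{-1}$. For all but finitely many $\theta$ we can define
$$Z_\theta=Z(e^{-i\theta}),\qquad\rho(\theta)=\frac1N\operatorname{Re}\operatorname{Tr}Z_\theta=\frac1N\big\|P(1-e^{-i\theta}T)^{-1}\big\|_2^2 .$$
The last equality is (2) for the map $e^{-i\theta}U$. We write $|\mathcal B|$ for the measure of a set of angles with respect to $d\theta/2\pi$.

**Lemma 2.5.** *The absolutely continuous part of $\mu$ is $\rho\,d\theta/2\pi$. For every $n$, the singular part has mass at most $\eta(n)$, and there is a trigonometric polynomial $\rho_n$ of degree less than $n$ with*
$$0\le\rho_n\le\frac{nK}N,\qquad\Big\|\mu-\rho_n\frac{d\theta}{2\pi}\Big\|_{TV}\le3\sqrt{\eta(n)} .$$

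*Proof.* For $m\ge0$, the matrix $W^m$ is a polynomial in the entries of $V$ with constant term $T^m$. The law of $V$ is invariant under multiplication by a phase, so $\mathbb EW^m=T^m$. The Poisson integral of $\mu$ at $re^{i\theta}$ is therefore $N^{-1}\operatorname{Re}\operatorname{Tr}Z(re^{-i\theta})$. By Fatou's theorem, $\rho$ is the density of the absolutely continuous part.

Set
$$f_n(\theta)=\sum_{m<n}e^{-im\theta}PT^m,\qquad\rho_n=\frac1N\|f_n\|_2^2 .$$
By (4) and the Cauchy–Schwarz inequality, $f_n$ has operator norm at most $\sqrt n$. Its rank is at most $K$, so $\rho_n\le nK/N$.

Let $\eta(\infty)=\lim_n\eta(n)$. By (4) and Parseval's identity,
$$\int\rho\,\frac{d\theta}{2\pi}=1-\eta(\infty),\qquad\int\rho_n\frac{d\theta}{2\pi}\le1,\qquad\int\big(\sqrt\rho-\sqrt{\rho_n}\big)^2\frac{d\theta}{2\pi}\le\eta(n).$$
The singular mass is thus $\eta(\infty)\le\eta(n)$. The Cauchy–Schwarz inequality gives $\int|\rho-\rho_n|\,d\theta/2\pi\le2\sqrt{\eta(n)}$, and the total variation bound follows. ∎

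Long-lived states can make $Z_\theta$ arbitrarily large. The next lemma shows that they do so only on a small set of angles.

**Lemma 2.6.** *For every $n\ge1$ and $\delta>0$,*
$$\big|\{\theta:\|Z_\theta\|_2>2\delta N\}\big|\le\frac{8n}{\delta^2N}+\frac{6\eta(n)}{\delta}.$$

*Proof.* Write
$$Z(w)=\Big(1+2\sum_{m=1}^{2n-1}w^mT^m+w^{2n}T^{2n}\Big)+w^{2n}\,T^nZ(w)T^n .$$
On $|w|=1$, the mean of the squared Hilbert–Schmidt norm of the bracket is at most $8nN$. By Chebyshev's inequality, this norm exceeds $\delta N$ on a set of measure at most $8n/\delta^2N$.

For the last term, let $X$ be the $N\times2N$ matrix $(T^{*n}\ \ T^n)$, and put $\Psi(w)=X^*Z(w)X/\delta N$. One block of $\Psi$ is $T^nZT^n/\delta N$. Since $T$ is a contraction, $\Psi+\Psi^*\ge0$ in the unit disc. Hence
$$|\det(1+\Psi)|^2\ge\det(1+\Psi^*\Psi)\ge1+\|\Psi\|_2^2 .$$
So $u=\log|\det(1+\Psi)|$ is a non-negative harmonic function, and
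$$u(0)\le\operatorname{Tr}\Psi(0)=2\eta(n)/\delta.$$
By Fatou's lemma, the mean of its boundary values is at most $u(0)$. Wherever $\|T^nZ_\theta T^n\|_2>\delta N$, we have $u\ge\frac12\log2$. The set of such angles has measure at most $4\eta(n)/(\delta\log2)\le6\eta(n)/\delta$. ∎

### 2.4 Proof of the main result

*Proof of Theorem 1.3.* We first show that the hypotheses of Theorem 1.4 hold at $\mu$-most angles.

Take $n=\lceil K^{1/4}N/K\rceil$. Then $n/N\to0$ and $n^2K/N^2\to0$. By (5) and monotonicity, $\eta(n)\to0$. Lemma 2.6 now gives
$$\|Z_\theta\|_2/N\to0\quad\text{in Lebesgue measure.} \tag{6}$$

Next we check that the unfolding is linear on the microscopic scale. For $a>0$, put
$$e_a(\theta)=\sup_{|t|\le a}\big|F(\theta+2\pi t/N)-F(\theta)-\rho(\theta)t\big| .$$
With $\nu=\mu-\rho_n\,d\theta/2\pi$, we have
$$e_a(\theta)\le N|\nu|\Big(\Big[\theta-\frac{2\pi a}N,\theta+\frac{2\pi a}N\Big]\Big)+a\,|\rho(\theta)-\rho_n(\theta)|+\frac{\pi a^2}{N}\|\rho_n'\|_\infty .$$
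Bernstein's inequality gives $\|\rho_n'\|_\infty\le n^2K/N$. By Lemma 2.5, for each fixed $a$,
$$\int e_a\frac{d\theta}{2\pi}\le9a\sqrt{\eta(n)}+\frac{\pi a^2n^2K}{N^2}\longrightarrow0. \tag{7}$$

To pass from Lebesgue measure to $\mu$, apply Lemma 2.5 at time $n_L$. For every Borel set $\mathcal B$,
$$\mu(\mathcal B)\le3\sqrt{\eta(n_L)}+(L+1)|\mathcal B| .$$
By (5), any sequence of sets with $|\mathcal B_N|\to0$ therefore has $\mu(\mathcal B_N)\to0$. So $\|Z_\theta\|_2/N$ and $e_a(\theta)$ tend to zero in $\mu$-probability. Lemma 2.5 also gives $\mu\{\rho<\delta\}\le\delta+\eta(n)$.

Let $\mathcal G_N$ be the set of angles which are not atoms of $\mu$, at which $Z_\theta$ is defined, and for which
$$\rho(\theta)\ge\delta_N,\qquad\|Z_\theta\|_2\le\delta_N^2N,\qquad e_{\delta_N^{-2}}(\theta)\le\delta_N .$$
If $\delta_N\to0$ slowly enough, then $\mu(\mathcal G_N)\to1$ and $N\delta_N\to\infty$.

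*Part 1.* Take any sequence $\vartheta_N\in\mathcal G_N$. Theorem 1.4 applies to $e^{-i\vartheta_N}U$, with $D=N\rho(\vartheta_N)$. So the points $D(\theta_j-\vartheta_N)/2\pi$ converge in law to $\mathrm{Sine}_\beta$. The non-decreasing maps
$$t\longmapsto F(\vartheta_N+2\pi t/D)-F(\vartheta_N)$$
converge locally uniformly to the identity. Hence $\Xi_N-F(\vartheta_N)$ has the same limit. As the sequence was arbitrary, the convergence is uniform over $\mathcal G_N$.

For uniform $x$, the angle $\Theta=\inf\{\theta:F(\theta)\ge x\}$ has law $\mu$ modulo $2\pi$. On the event $\Theta\in\mathcal G_N$ we have $F(\Theta)=x$. This proves part 1.

*Part 2.* Put $f_a(\Xi)=a^{-1}\int_0^af(\Xi-y)\,dy$, which is again bounded and continuous, and put $\bar f=\mathbb Ef(\mathrm{Sine}_\beta)$. By periodicity, $f(\Xi_N-x)$ and $f_a(\Xi_N-x)$ have the same average over $x\in[0,N]$. Part 1 then gives
$$\limsup_{N\to\infty}\ \mathbb E\Big|\frac1N\int_0^Nf(\Xi_N-x)\,dx-\bar f\Big|\le\mathbb E\big|f_a(\mathrm{Sine}_\beta)-\bar f\big| .$$
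The right side tends to zero as $a\to\infty$, by ergodicity.

*Part 3.* The indicator that $(0,s]$ contains no point is almost surely continuous at $\mathrm{Sine}_\beta$. Approximating it from above and below by continuous functions, part 2 gives
$$\frac1N\sum_{j=1}^N(\mathsf s_j-s)_+=\frac1N\int_0^N\mathbf 1\big(\Xi_N\cap(x,x+s]=\emptyset\big)\,dx\longrightarrow E_\beta(s)$$
in probability. The left side is convex in $s$, with right derivative $-N^{-1}\#\{j:\mathsf s_j>s\}$. Since $E_\beta$ is differentiable, the derivatives converge as well. ∎

## 3 Proof of results for quantum maps

Put $c(m)=\operatorname{Tr}(PU^{-m}PU^m)=\|PU^mP\|_2^2$, so that $c(0)=K$ and $c(-m)=c(m)$. Expanding the square in Definition 1.2 gives
$$v(n)=\frac{N}{n^2K^2}\sum_{m,m'=0}^{n-1}c(m-m')-1. \tag{8}$$

*Proof of Corollary 1.6.* The case $m=0$ of (1) gives $K/N\to\operatorname{vol}(\mathcal O)$. Thus $K\to\infty$, and for fixed $L$ the time $n_L$ is bounded in $N$ and at least $L$. By (1) and (8), for fixed $n$,
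$$v(n)\longrightarrow\Big\|\frac1{n\operatorname{vol}(\mathcal O)}\sum_{m<n}\mathbf 1_{\mathcal O}\circ\kappa^m-1\Big\|_{L^2}^2 .$$
This tends to zero as $n\to\infty$ by von Neumann's ergodic theorem, so (E) holds. ∎

*Proof of Corollary 1.7.* We use a standard property of the Weil representation [HB]. If a matrix in $SL_2(\mathbb Z/N)$ has non-zero upper right entry, then all entries of its image have modulus $N^{-1/2}$.

By the Cayley–Hamilton theorem, $\mathcal A^m=u_m\mathcal A-u_{m-1}1$ for integers $u_m$. Hyperbolicity gives $\mathcal A_{12}\ne0$, so $N\nmid\mathcal A_{12}$ for large $N$. Then $(\mathcal A^m)_{12}\equiv0$ forces $u_m\equiv0$, and hence $\mathcal A^m\equiv\pm1$. Therefore
$$c(m)=K^2/N\qquad\text{for }0<|m|<\mathsf p .$$

Suppose that $K\mathsf p/N\to\infty$. Elements of $PSL_2(\mathbb Z/N)$ have order at most $N$, so $K\to\infty$. For each $L$ we have $n_L\le\mathsf p$ when $N$ is large. Then (8) gives $v(n_L)\le N/(n_LK)\le1/L$, which proves (E).

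For the second claim, note that $U^{2\mathsf p}$ is scalar, so $U$ has at most $2\mathsf p$ eigenspaces. An eigenspace of dimension $d$ meets $\ker P$ in dimension at least $d-K$, and $W=U$ on $\ker P$. At least $N-2\mathsf p(K+1)$ spacings therefore vanish. Under the stated condition this is a positive proportion, which contradicts conclusion 3 because $-E_\beta'(0)=1$.

Finally, a prime with $\mathsf p\le y$ divides $\mathcal A_{12}\prod_{m\le y}u_m$. This is a non-zero integer of size $e^{O(y^2)}$, so there are $O(y^2)$ such primes. Hence $\mathsf p\ge N^{(1-\varepsilon)/2}$ on a set of primes of density one. ∎

*Proof of Corollary 1.8.* For a uniformly random projection and a deterministic unitary $X$, the second moment formula for Haar measure gives
$$\mathbb E\operatorname{Tr}(PXPX^*)=\frac{K(KN-1)}{N^2-1}+\frac{K(N-K)}{N(N^2-1)}|\operatorname{Tr}X|^2\le\frac{K^2}N+\frac K{N^2}|\operatorname{Tr}X|^2 .$$
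Inserting this in (8), we obtain
$$\mathbb E\,v(n_L)\le\frac1L\Big(1+\frac2{N^2}\sum_{m=1}^{n_L}|\operatorname{Tr}U^m|^2\Big).$$

Fix $\varepsilon>0$. By hypothesis we can choose numbers $L_k$, and a slowly diverging sequence $k_N$, such that $\mathbb E\,v(n_{L_k})\le\varepsilon4^{-k}$ for $1\le k\le k_N$. By Markov's inequality, with probability at least $1-\varepsilon$,
$$v(n_{L_k})\le2^{-k}\qquad\text{for all }1\le k\le k_N .$$
Every sequence of projections chosen from these events satisfies (E). The convergence in conclusion 3 is therefore uniform over them. Letting $\varepsilon\to0$ completes the proof. ∎
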